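# Sharp confinement exponents for nonnegative vorticity in two-dimensional Euler flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far a nonnegative planar vorticity of given mass and initial radius can spread in time $t$. The known upper bound $t^{1/4}$ is optimal. Under threefold and fourfold rotational symmetry the optimal exponents are $1/5$ and $1/6$. On the cylinder $\mathbb R\times\mathbb T$ we lower the known exponent from $1/3$ to $1/4$, with no symmetry assumption.

## 1. Introduction

Consider the Euler equation in $\mathbb R^2=\mathbb C$, with the factor $1/2\pi$ absorbed into time:
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=x^\perp/|x|^2 .$$
Let $\mathcal P_k$ be the set of bounded $\omega_0\ge0$ of mass one that are supported in the closed unit disc and invariant under rotation by $2\pi/k$. Up to scaling, $\mathcal P_1$ contains every nonzero, bounded, compactly supported, nonnegative vorticity. For the corresponding Yudovich solutions put
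$$\mathcal R_k(t)=\sup_{\omega_0\in\mathcal P_k}\ \sup\{|x|:x\in\operatorname{supp}\omega(t)\}.$$

### Previous results

Marchioro [M] proved that the support radius is $O(t^{1/3})$. Iftimie, Sideris and Gamblin [ISG] obtained $O((t\log t)^{1/4})$, and Serfati obtained the same bound with iterated logarithms (see [CFW]). Recently Cao, Fan and Wang [CFW, Theorem 1.1] removed the logarithm, with constants independent of $\|\omega_0\|_\infty$:
$$\mathcal R_1(t)\le C(1+t)^{1/4}.\tag{1}$$
To my knowledge, the exponent $1/4$ has not been lowered under any rotational symmetry, and no polynomial lower bound is known. (The recent preprint [FGL], which I have not been able to consult, concerns large diameter growth for patches.)

On the cylinder, Choi and Denisov [CD] proved the bound $O(t^{1/3}\log^2t)$. Buttà and Cavallaro [BC] refined it to $o((t\log^\alpha t)^{1/3})$ for every $\alpha>1$.

### New results

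**Theorem 1.** For $t\ge2$,
$$\mathcal R_3(t)\le Ct^{1/5}\log^2t,\qquad \mathcal R_k(t)\le C_k\,t^{1/6}\log^2t\quad(k\ge4).$$

**Theorem 2.** Let $k\in\{2,3,4\}$. There is a $k$-fold symmetric motion of $3k$ identical point vortices in whose flow some fluid particle satisfies $|X(t)|\ge ct^{1/(k+2)}$ for all $t\ge0$. Consequently $\mathcal R_k(t)\ge c't^{1/(k+2)}$, even if the supremum is restricted to smooth data.

Since $\mathcal R_1\ge\mathcal R_2$, these theorems and (1) determine the optimal exponents.

**Corollary.** As $t\to\infty$,
$$\mathcal R_1(t)\asymp\mathcal R_2(t)\asymp t^{1/4},\qquad \mathcal R_3(t)=t^{1/5+o(1)},\qquad \mathcal R_4(t)=t^{1/6+o(1)}.$$

**Theorem 3.** On $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ let $u=\nabla^\perp G*\omega$, where $G=\frac12\log(\cosh x_1-\cos x_2)$. If $\omega_0\ge0$ is bounded and compactly supported, then
$$\operatorname{supp}\omega(t)\subset\{|x_1|\le C(\omega_0)(1+t)^{1/4}\}.$$

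Theorems 1 and 3 apply to each individual solution. In the lower bound for $\mathcal R_k(t)$, the smooth datum and its maximum depend on $t$. I do not show that a single bounded vorticity attains these rates. I also do not determine the optimal exponents for $k\ge5$ or for the cylinder.

### Method

To prove stability of a rectangular patch, Beichman and Denisov [BD] split the Green function of the cylinder as
$$G=\tfrac12|x_1|-\tfrac12\log2+\log|1-e^{-|x_1|+ix_2}|.\tag{2}$$
The energy becomes a one-dimensional Coulomb energy of the averaged vorticity, plus a remainder. The remainder has a mean-zero, rapidly decaying kernel, and the one-dimensional part controls it.

We use this idea locally and dynamically, by applying a maximum principle to the one-dimensional Coulomb *potential*. Where a parabola touches this potential from above, the averaged vorticity has small density at all scales, so the remainder is small. This proves Theorem 3.

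In logarithmic polar coordinates, (2) is also a splitting of the planar Green function. There we add a localized piece of the remainder energy to the potential. Because of differential rotation, this cancels the quadratic part of the flux, as in a normal form, and gives Theorem 1.

Theorem 2 is independent of these arguments. It uses Melnikov's method, applied to vortices by Ziglin [Z], and steering by symbolic dynamics in the spirit of Mather and of Gelfreich and Turaev [GT].

## 2. The one-dimensional potential and the cylinder

Fix a smooth nondecreasing function $h_1$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\ell\ge1$ let $h(\sigma)=h_1(\sigma/\ell)$ and $H(\sigma)=\int_0^\sigma h$. For a compactly supported measure $\nu\ge0$ on $\mathbb R$, set
$$W(a)=\int H(s-a)\,d\nu(s),\qquad \delta_r^2W(a)=W(a+r)+W(a-r)-2W(a).$$
The function $W$ is nonnegative, nonincreasing and convex. Moreover,
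$$\nu\{s\ge a+r\}\le 2W(a)/r\qquad(r\ge2\ell),\tag{3}$$
$$\nu\{|s-a|\le r/4\}\le 2\delta_r^2W(a)/r\qquad(r\ge4\ell).\tag{4}$$
Indeed, $H(\sigma)\ge\sigma-\ell$, and
$$\delta_r^2H(\sigma)=\int(r-|\sigma-\xi|)_+h'(\xi)\,d\xi\ge(r-|\sigma|-\ell)_+ .$$

**Proof of Theorem 3.** Constants may depend on $\omega_0$. Translate so that $\int x_1\omega_0=0$. The mass, $\int x_1\omega$ and $\iint G(x-y)\omega\omega$ are conserved [BD, Proposition 2.1]. The last term of (2) is integrable, so $\iint|x_1-y_1|\omega\omega$ stays bounded. Jensen's inequality then gives $\int|x_1|\omega\le w_0$ for all time, as in [CD, Proposition 3.1].

Take $\ell=1$ and let $\nu$ be the $x_1$-marginal of $\omega(t)$. Then $W(a,t)\le w_0$ for $a\ge0$. By antisymmetry,
$$\partial_tW(a,t)=-\tfrac12\iint\big(h(x_1-a)-h(y_1-a)\big)\,\partial_2G(x-y)\,\omega(x)\omega(y).$$
We have $|\partial_2G(x)|\le1/(2|\sinh x_1|)$. The difference of the $h$'s is $O(\min(1,|x_1-y_1|))$, and it vanishes unless $|x_1-a|+|y_1-a|\le|x_1-y_1|+2$. Hence
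$$|\partial_tW(a,t)|\lesssim\Big(\int e^{-|s-a|}d\nu(s)\Big)^2.\tag{5}$$

Fix $T\ge2$. Suppose that $a_0$ lies to the right of the initial support and that $W(a_0,\cdot)\le w$ on $[0,T]$. With $C_0$ large, put
$$D=C_0\big((Tw)^{1/4}+\log(2+T/w)\big),\qquad a_1=a_0+2D,\qquad\rho=w/D^2 .$$
We claim that $W(a_1,\cdot)\le w/2$ on $[0,T]$.

Otherwise $W(a,t)-\rho(a-a_1)^2-wt/(2T)$ has a positive maximum on $[a_0,\infty)\times[0,T]$. It is attained at a point with $t>0$ and $|a-a_1|<D$. There $\partial_tW\ge w/(2T)$, and $\delta_r^2W\le2\rho r^2$ for $r\le D$. By (4) and (5),
$$w/T\lesssim(\rho+e^{-D/4})^2\lesssim w^2D^{-4}+e^{-D/2}.$$
This is false for large $C_0$, which proves the claim.

Apply the claim with $w=2^{-j}w_0$ for $O(\log T)$ successive values of $j$. The steps add up to $O(T^{1/4}+\log^2T)$. We obtain $a\lesssim T^{1/4}$ with $W(a,\cdot)\le T^{-2}$ on $[0,T]$.

By (3), the mass in $\{x_1\ge a+2\}$ is at most $T^{-2}$. Since $|\partial_2G(x)|\lesssim1/|x|$, this mass induces a horizontal velocity $O(\|\omega_0\|_\infty^{1/2}/T)$. The remaining mass induces a horizontal velocity $O(1/T)$ in $\{x_1\ge a+3+\log T\}$. So no particle advances more than $O(1)$ into that region by time $T$. The same argument applies on the left. ∎

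## 3. Proof of Theorem 1

Let $k\ge3$. In this section constants depend only on $k$. Let $A$ be large, and put
$$\kappa=\tfrac12\min(k,4),\quad L=\log A,\quad T=(A/L^4)^{1+\kappa},\quad \ell=L^5,\quad D=\frac A{100L}.$$
We shall prove that
$$\operatorname{supp}\omega(t)\subset\{|x|^2\le9A\}\qquad(0\le t\le T).\tag{6}$$
This implies the theorem, because $\sqrt A=T^{1/(2+2\kappa)}L^2$ and $L\asymp\log T$.

Write $d\mu=\omega(t)\,dx$, $s=|x|^2$ and $s'=|y|^2$. Let $s_+$ and $s_-$ be the larger and smaller of $s,s'$, and let $\theta,\theta'$ be the polar angles of $x,y$. The measure $\mu$ stays $k$-fold symmetric. Conservation of the moment of inertia gives $\int s\,d\mu\le1$, and hence $\int s^p\,d\mu\le1$ for $0\le p\le1$.

### 3.1. Splitting the kernel

Against a $k$-fold symmetric measure, $\log|x-y|$ may be replaced by
$$\tfrac1k\log|x^k-y^k|=\tfrac12\log s_++g(x,y).$$
Here $g$ is symmetric, and $g=\frac1k\log|1-(y/x)^k|$ for $|y|<|x|$. This is (2) in logarithmic polar coordinates. Note that
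$$\partial_{\theta'}g=-\partial_\theta g,\qquad K(x)\cdot\nabla=s^{-1}\partial_\theta,\qquad u\cdot\nabla s=-2\int\partial_\theta g\,d\mu(y).\tag{7}$$
Put $q=(s_-/s_+)^{k/2}$. Since $1-q\ge|s-s'|/s_+$, we have
$$|g|\lesssim q\log\frac{2s_+}{|s-s'|},\qquad|\nabla_x^jg|\lesssim q\Big(\frac{s_+}{|x|\,|s-s'|}\Big)^j\quad(j=1,2).\tag{8}$$

**Lemma 4.** Let $\mathcal N=\{(x,y):\frac14\le s/s'\le4\}$. For $F\in C^2(\mathbb R^2)$,
$$\Big|\int\nabla F\cdot(u-K)\,d\mu\Big|\lesssim\int\frac{|\nabla F|}{|x|^3}d\mu+\iint_{\mathcal N}\frac{|\nabla F(x)-\nabla F(y)|}{|x-y|}d\mu\,d\mu.\tag{9}$$
Suppose also that $|\nabla^jF|\le M|x|^{-j}(s/A)^{1+\kappa}$ for $j=1,2$ on a disc centred at $0$, possibly the whole plane. Then both integrals on the right, restricted to points of that disc, are $O(MA^{-1-\kappa})$.

*Proof.* Write $(u-K)(x)=\int(K(x-y)-K(x))\,d\mu(y)$. On $s'<s/4$ the integrand may be replaced by $\nabla_x^\perp g$, which is $O(s'/|x|^3)$. On $s'>4s$ the integrand is $O(1/|x|)$, hence also $O(s'/|x|^3)$. The term $K(x)$ obeys the same bound on $\mathcal N$. These contributions give the first integral in (9). Symmetrizing the term $K(x-y)$ on $\mathcal N$ gives the second.

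Under the additional hypothesis, the two integrands are at most $CMA^{-1-\kappa}$ times $s^{\kappa-1}$ and $(ss')^{\kappa/2}$ respectively. Now use $1\le\kappa\le2$. ∎

### 3.2. The localized energy

Let $W(a,t)=\int H(s-a)\,d\mu$, so that $W\le1$ for $a\ge0$. Fix a smooth even function $\chi$ with values in $[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For $a\in[A,3A]$ define
$$B_a(x,y)=\frac{h(s-a)-h(s'-a)}{1/s-1/s'}\,\chi\Big(\frac{s-s'}\ell\Big)\,g(x,y),$$
$$F(x)=\int B_a(x,y)\,d\mu(y),\qquad E(a,t)=\iint B_a\,d\mu\,d\mu .$$
The kernel $B_a$ is smooth and symmetric. Since $\mu$ is transported by a continuous velocity field, $W$ and $E$ are $C^1$ in time. By (7),
$$\partial_tW=-\iint\big(h(s-a)-h(s'-a)\big)\partial_\theta g\,d\mu\,d\mu,\qquad\partial_tE=2\int\nabla F\cdot u\,d\mu,$$
$$2\int\nabla F\cdot K\,d\mu=\iint\big(h(s-a)-h(s'-a)\big)\chi\,\partial_\theta g\,d\mu\,d\mu .$$
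Therefore
$$\partial_t(W+E)=-\iint\big(h(s-a)-h(s'-a)\big)(1-\chi)\,\partial_\theta g\,d\mu\,d\mu+2\int\nabla F\cdot(u-K)\,d\mu.\tag{10}$$

Set $\Lambda(x)=\min(A,\ell+|s-a|)$. On the support of $B_a$ we have $s_+\ge a$, $s_-\le a+\ell$ and $|s-s'|\ge\ell$. Hence, on this support,
$$|s-s'|\gtrsim\Lambda(x)+\Lambda(y),\qquad\frac{s_+}{|s-s'|}\lesssim\frac A{\Lambda(x)},\qquad ss'q\le s_-^2\lesssim A\min(s',A).\tag{11}$$
Each $x$-derivative of a factor of $B_a$ costs at most $CA/(|x|\Lambda(x))$. For $g$ this follows from (8). Derivatives of $\chi$ occur only where $|s-s'|\asymp\ell$, and derivatives of $h$ only where $s\asymp A$ and $\Lambda(x)\asymp\ell$. Thus
$$|\nabla_x^jB_a|\lesssim L\Big(\frac A{|x|\Lambda(x)}\Big)^j\frac{ss'q}{|s-s'|}\qquad(j=0,1,2).\tag{12}$$

### 3.3. Halving the potential

**Proposition 5.** Let $a_0\in[A,2A]$ and $0<w\le1$. If $W(a_0,\cdot)\le w$ on $[0,T]$, then $W(a_0+3D,\cdot)\le w/2$ on $[0,T]$.

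Assume the hypothesis. Put $a_1=a_0+3D$, $\mathcal I=[a_1-D,a_1+D]$ and $\rho=w/D^2\asymp wL^2/A^2$. Call $a\in\mathcal I$ *good at time* $t\le T$ if
$$\delta_r^2W(a,t)\le6\rho r^2\qquad\text{for all }r\in[\ell,D].$$

**Lemma 6.** If $a$ and $b$ are good at time $t$, then
$$|E(a,t)|\le\frac w{16},\qquad|E(a,t)-E(b,t)|\le\rho\Big((a-b)^2+\frac{\ell^2}2\Big),\qquad|\partial_t(W+E)(a,t)|\le\frac w{16T}.$$

*Proof.* Let $\mu^+$ and $\mu^-$ be the restrictions of $\mu$ to $\{s\ge a-D\}$ and $\{A/8\le s<a-D\}$. By (3) and (4),
$$\mu^+\{|s-a|\le r\}\lesssim\rho\min(r,D)\qquad(r\ge\ell).\tag{13}$$
Summing dyadically for $\mu^+$, and using $\int s\,d\mu\le1$ elsewhere, we get
$$P^+:=\int\frac{d\mu^+}\Lambda\lesssim\frac{wL^3}{A^2},\qquad P^-:=\int\frac{d\mu^-}\Lambda\lesssim\frac L{A^2},\qquad\int\frac{\min(s,A)}\Lambda d\mu\lesssim\frac{L^3}A .$$
Together with (11) and (12), this yields
$$\int|\nabla_x^jB_a|\,d\mu(y)\lesssim L^4\Big(\frac A{|x|\Lambda(x)}\Big)^j\times\begin{cases}1,&s\ge a,\\ w,&s<a.\end{cases}\tag{14}$$
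The factor $w$ appears because only $s'\ge a$ contributes when $s<a$. If $s\le A/2$, then in addition $\Lambda(x)\asymp A$, $s'\le2|s-s'|$ and $q\le(s/A)^\kappa$. So (12) and (13) give
$$|\nabla^jF|\lesssim wL^2|x|^{-j}(s/A)^{1+\kappa}\qquad(s\le A/2).\tag{15}$$

*First bound.* The kernel $B_a$ vanishes unless $s_+\ge a$. Hence $|E|\lesssim L^4\rho D$, which is at most $w/16$ for large $A$.

*Second bound.* Suppose $a<b$. The difference $B_a-B_b$ vanishes unless $s$ or $s'$ lies in $[a,b+\ell]$. By (13), and (14) at both levels,
$$|E(a)-E(b)|\lesssim L^4\rho\,(b-a+\ell).$$
This suffices, since $L^4=o(\ell)$.

*Third bound.* In the first term of (10), both $s$ and $s'$ lie within $3\ell$ of $a$, and the integrand is $O(A/\ell)$ by (8). This term is therefore $O(A\ell\rho^2)=O(wL^9A^{-3})$.

For the second term we use (9). By (15) and Lemma 4, the parts in which all points lie in $\{s\le A/2\}$ contribute $O(wL^2A^{-1-\kappa})$. In the remaining parts, all points lie in $\{s\ge A/8\}$. By (14), the remaining single integral is
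$$\lesssim L^4A^{-1}(P^++wP^-)\lesssim wL^7A^{-3}.$$

For the double integral, we claim that when $s,s'\ge A/8$,
$$\frac{|\nabla F(x)-\nabla F(y)|}{|x-y|}\lesssim\frac{L^4A}{\Lambda(x)\Lambda(y)},$$
with an extra factor $w$ if $s,s'<a$. Assume $\Lambda(x)\ge\Lambda(y)$, and note that $\Lambda$ is $C\sqrt A$-Lipschitz. Let $c$ be small.

- If $|x-y|\le c\Lambda(x)/\sqrt A$, then $\Lambda(z)\asymp\Lambda(x)$ and $|z|\gtrsim\sqrt A$ on the segment from $x$ to $y$. Use (14) with $j=2$.
- Otherwise, use (14) with $j=1$ at both endpoints.

The factor $w$ is retained because the disc $\{s<a\}$ is convex. This proves the claim, so the remaining double integral is
$$\lesssim L^4A\big((P^+)^2+P^+P^-+w(P^-)^2\big)\lesssim wL^{10}A^{-3}.$$
Altogether $|\partial_t(W+E)|\lesssim w(L^2A^{-1-\kappa}+L^{10}A^{-3})$. By the choice of $T$, this is at most $w/(16T)$ for large $A$. ∎

*Proof of Proposition 5.* Let $V(a,t)=W(a,t)-\rho(a-a_1)^2$ for $a\ge a_0$. It is negative outside $\mathcal I$.

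Suppose $W(a_1,t)>w/2$ at some time $t\le T$. A maximizer of $V(\cdot,t)$ then lies in $\mathcal I$. It satisfies $\delta_r^2W\le2\rho r^2$ for $r\le D$, so it is good. Hence the function
$$\Psi=V+E-\frac{wt}{8T}$$
has a maximum greater than $w/4$ on the compact set of good pairs $(a,t)$. Let it be attained at $(a_*,t_*)$. Then $V(a_*,t_*)>0$. Also $t_*>0$, because $W=E=0$ on $\mathcal I$ initially.

We show that $a_*$ is good with room to spare, by a penalization as in the theory of viscosity solutions. At time $t_*$, let $b$ maximize $V(a)-\rho(a-a_*)^2$ over $a\ge a_0$. Then $V(b)>0$, so $b\in\mathcal I$. Also $\delta_r^2W(b)\le4\rho r^2$ for $r\le D$, so $b$ is good. The maximality of $\Psi$ and Lemma 6 give
$$V(b)-\rho(b-a_*)^2\le V(a_*)+\rho\ell^2/2 .$$
By the choice of $b$, this inequality holds with any $a\ge a_0$ in place of $b$. Taking $a=a_*\pm r$ and adding, we get
$$\delta_r^2W(a_*,t_*)\le4\rho r^2+\rho\ell^2\le5\rho r^2\qquad(\ell\le r\le D).$$
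By continuity, $a_*$ is good at all times near $t_*$. Therefore $\partial_t\Psi(a_*,t_*)\ge0$. This contradicts the third bound of Lemma 6. ∎

Apply the proposition $\lfloor30L\rfloor$ times, starting from $a_0=A$ and $w=1$. This gives $W(2A,\cdot)\le2A^{-20}$. By (3),
$$\mu\{s\ge3A\}\le\eta:=A^{-10}\qquad(0\le t\le T).\tag{16}$$

### 3.4. From small mass to no mass

Let $\beta(y)=1-h_1(s'/A-3)$ and $\mu^o=(1-\beta)\mu$. By (16), the mass $m_0$ of $\mu^o$ is at most $\eta$. Write $u=u^i+u^o$, where $u^o=K*\mu^o$. For $s\ge5A$,
$$u^i=(1-m_0)K+v,\qquad v=\int\nabla_x^\perp g\,\beta\,d\mu(y)=O(|x|^{-3}).$$

In this region define a corrected squared radius
$$J(x,t)=s+\int\widetilde B(x,y)\,d\mu(y),\qquad\widetilde B=\frac{2\beta(y)g(x,y)}{1/s-1/s'} .$$
The kernel $\widetilde B$ vanishes for $s'\ge4A$, and
$$|\nabla_x^i\nabla_y^j\widetilde B|\lesssim|x|^{-i}|y|^{-j}s'(s'/A)^\kappa\qquad(i+j\le2).$$
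In particular $|\nabla^i(J-s)|\lesssim|x|^{-i}$ for $i\le2$. By (7),
$$v\cdot\nabla s+\int\big(K(x)\cdot\nabla_x+K(y)\cdot\nabla_y\big)\widetilde B\,d\mu(y)=0 .$$
Lemma 4, applied to $\widetilde B(x,\cdot)$ with $M\asymp A$, now gives
$$(\partial_t+u^i\cdot\nabla)J=\int\nabla_y\widetilde B\cdot(u-K)(y)\,d\mu(y)+(v-m_0K)\cdot\nabla(J-s)=O(A^{-\kappa}).$$

Put $\phi=h_1(J/A-t/T-6)$ for $s\ge5A$, and $\phi=0$ elsewhere. Then $\phi=1$ for $s\ge9A$, and $|\nabla^j\phi|\lesssim A^{-j/2}$ for $j\le2$. Since $T=o(A^{1+\kappa})$, we also have $(\partial_t+u^i\cdot\nabla)\phi\le0$.

We finish with a moment convolution argument, following an idea of [CFW]. Let $m_n=\int\phi^n\,d\mu^o$. For $n\ge1$ this equals $\int\phi^n\,d\mu$ and vanishes at $t=0$. For $n\ge2$,
$$\dot m_n\le\frac12\iint\frac{|\nabla\phi^n(x)-\nabla\phi^n(y)|}{|x-y|}\,d\mu^o\,d\mu^o\le\frac{Cn}A\sum_{i+j=n-2}m_im_j .$$
Here we factored $\phi^{n-1}(x)-\phi^{n-1}(y)$ and used $m_{n-1}\le m_{n-2}$.

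Let $r(t)=\frac14(1+t/T)$. We claim that
$$m_n\le\frac{16\,\eta\,r^n}{(n+1)^2}\qquad\text{on }[0,T].$$
This is clear for $n=0,1$. If it holds below $n$, then $\dot m_n\le C\eta^2A^{-1}n\,r^{n-2}(n+1)^{-2}$. Since $\eta T/A\to0$, this is less than the derivative of the claimed bound. The claim follows by induction.

Letting $n\to\infty$ shows that $\phi\le\frac12$ on $\operatorname{supp}\mu$. This proves (6) and Theorem 1. ∎

## 4. Proof of Theorem 2

The notation of this section is independent of the previous ones. We use $k$ widely separated triples of vortices. The triples make repeated excursions from an unstable collinear state. We time these excursions so that each one pushes a distant particle outward.

### 4.1. The equations

Let $k\in\{2,3,4\}$ and $\zeta=e^{2\pi i/k}$. Place unit vortices at $\zeta^lz_j$, for $0\le l<k$ and $j=1,2,3$. They move by
$$\dot{\bar z}_j=-i\sum_{(l,j')\ne(0,j)}\frac1{z_j-\zeta^lz_{j'}} .$$
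Write $z_j=Z+ae^{2\pi ij/3}+be^{-2\pi ij/3}$, and put
$$P=ab,\qquad\Delta=a^3-b^3,\qquad N=\tfrac12(|a|^2+|b|^2),\qquad\Theta=\arg Z .$$
Then $\sum_j(z_j-Z)^2=6P$, and $|\Delta|$ is a constant multiple of $\prod_{j<j'}|z_j-z_{j'}|$. With sums over $1\le l<k$, set
$$S_1=\sum\frac1{1-\zeta^l}=\frac{k-1}2,\qquad S_2=\sum\frac1{(1-\zeta^l)^2}=\sum\frac{1+\zeta^{2l}}{(1-\zeta^l)^3}=\frac{(k-1)(5-k)}{12}\ne0 .$$
For bounded $a,b$ and $|Z|\asymp\rho\gg1$, Taylor expansion gives
$$\dot{\bar a}=-\frac{ia^2}\Delta+\frac{3iS_2b}{Z^2}+O(\rho^{-3}),\qquad\dot{\bar b}=\frac{ib^2}\Delta+\frac{3iS_2a}{Z^2}+O(\rho^{-3}),\tag{17}$$
$$\dot{\bar Z}=-\frac{3i}Z\Big(S_1+\frac{2S_2P}{Z^2}+O(\rho^{-3})\Big).\tag{18}$$
In particular,
$$\dot P=iP+f+O(\rho^{-2}),\qquad f:=\frac{i(\bar a^2b-a\bar b^2)}{\bar\Delta}-iP.\tag{19}$$

The shape of a triple is described by
$$n=\frac{|a|^2-|b|^2}{2N},\qquad\varphi=3(\arg a-\arg b).$$
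The quantity
$$\mathcal E=\log\frac{|\Delta|^2}{N^3}=\log\big(2+6n^2-2(1-n^2)^{3/2}\cos\varphi\big)$$
depends only on the shape. From (17),
$$\dot{\mathcal E}=18S_2\operatorname{Re}\frac{f+iP(1-1/N)}{Z^2}+O(\rho^{-3}).\tag{20}$$

### 4.2. An isolated triple

When $\rho=\infty$, both $N$ and $|\Delta|$ are conserved. Take $N=1$ and $|\Delta|=2$. Then $|a|^2=1+n$, $|b|^2=1-n$ and $\operatorname{Re}(a^3\bar b^3)=3n^2-1$. By (17),
$$\dot n=-\tfrac12\operatorname{Im}(a^3\bar b^3),\qquad\frac d{dt}\arg a=\frac{2+3n+n^3}{4(1+n)},$$
and $\arg b$ obeys the same formula with $-n$ in place of $n$. Hence
$$4\dot n^2=3n^2-6n^4-n^6,\qquad\frac d{dt}\arg P=\frac{2-3n^2-n^4}{2(1-n^2)},\qquad|P|^2=1-n^2.\tag{21}$$
With $\lambda=\sqrt3/2$, these equations have the solution
$$n(t)=\big(1+\lambda^{-1}\cosh2\lambda t\big)^{-1/2},\qquad P(t)=e^{it}\,\frac{\cosh(\lambda t-i\pi/4)}{\cosh(\lambda t-i\pi/12)}.\tag{22}$$
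To check the formula for $P$, use
$$2|\cosh(u-iv)|^2=\cosh2u+\cos2v,\qquad\partial_u\arg\cosh(u-iv)=-\frac{\sin2v}{\cosh2u+\cos2v}.$$

Along (22) the shape runs from $(n,\varphi)=(0,-\pi)$ to $(0,\pi)$, and $\partial_n\mathcal E>0$. The endpoints are hyperbolic saddles: the linearization at $(0,\pi)$ is $\dot n=\frac12(\varphi-\pi)$, $\dot\varphi=\frac32n$. Since $n^2<\frac12$, (21) shows that $\frac d{dt}\arg P\ge\frac18$ on this connection.

We can rewrite (22) as $P=e^{it}\big(\lambda-\frac i2\tanh(\lambda t-\frac{i\pi}{12})\big)$. Thus
$$f=-\frac{i\lambda}2\,e^{it}\operatorname{sech}^2\Big(\lambda t-\frac{i\pi}{12}\Big).$$
In particular $f$ vanishes at the saddles. Shifting the contour gives
$$\hat f:=\int_{\mathbb R}f\,dt=-\frac{i\pi e^{-\pi/(12\lambda)}}{2\lambda\sinh(\pi/(2\lambda))}\ne0.\tag{23}$$

### 4.3. A transverse homoclinic orbit

The full system conserves the moment of inertia. Fix its value by $|Z|^2+2N=\rho^2$. The system also conserves the energy
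$$\log|\Delta|+\tfrac12\sum_{l\ne0}\sum_{j,j'}\log|z_j-\zeta^lz_{j'}|=\log|\Delta|+\mathrm{const}(\rho)+O(\rho^{-2}).$$
Choose its value so that $|\Delta|=2+O(\rho^{-2})$.

Take the quotient of this level set by rotations and by cyclic relabelling of $z_1,z_2,z_3$. Restrict to shapes in a small fixed neighbourhood of the closure of the connection (22). The result is a three-manifold $\mathcal M$ with coordinates
$$n,\qquad\varphi,\qquad\alpha=\arg a+\arg b-2\Theta .$$
The pair $(\varphi,\alpha)$ is taken modulo the lattice generated by $(2\pi,2\pi)$ and $(0,4\pi)$. In particular, the two saddles give the same closed curve in $\mathcal M$.

By the implicit function theorem, $N$ and $|Z|/\rho$ are smooth functions of $(n,\varphi,\alpha,1/\rho)$, including at $1/\rho=0$. So is the reduced vector field. The error estimates above therefore hold with derivatives in these coordinates.

Since $\dot\alpha>0$ on $\mathcal M$, we may use $\alpha$ as time. The shape then obeys an autonomous planar system with first integral $\mathcal E$, plus a periodic perturbation $\rho^{-2}V_1+O(\rho^{-3})$.

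Melnikov's theorem [GH, §4.5] says that the saddles persist as hyperbolic periodic orbits, and that their invariant manifolds cross transversally near each simple zero of the integral of $d\mathcal E(V_1)$ along the connection. Let $\alpha_0$ be the value of $\alpha$ at the point $t=0$ of (22). By (20), this integral is
$$18S_2\operatorname{Re}(e^{i\alpha_0}\hat f).$$
By (23) it has simple zeros. Fix one of them, $\alpha_0$.

For large $\rho$, the flow on $\mathcal M$ thus has a hyperbolic closed orbit $\Gamma$ within $O(\rho^{-2})$ of $\{n=0,\varphi=\pi\}$, and a transverse homoclinic orbit $\gamma$ to it. As $\rho\to\infty$, $\gamma$ converges on compact time intervals to (22) with phase $\alpha_0$. By the stable manifold theorem,
$$\operatorname{dist}(\gamma(t),\Gamma)\le Ce^{-c|t|}\quad\text{uniformly in }\rho.\tag{24}$$
By (18), $\Theta$ increases by an amount $\theta_0\asymp\rho^{-2}$ during one period of $\Gamma$.

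### 4.4. The impulse of one excursion

The radial motion of a distant particle is driven by $Q=\rho^{2-k}\sum_jz_j^k$. Say that a function has *weight* $k$ if it is $e^{ik\Theta}$ times a smooth function on $\mathcal M$. The function $Q$ has weight $k$.

**Lemma 7.** For large $\rho$ there is a bounded function $Y$ of weight $k$ such that $\widetilde Q=Q-\dot Y$ vanishes over $\Gamma$ and
$$\beta:=\int_{\mathbb R}\widetilde Q\,dt\ne0 .$$
The integral is taken along the lift of $\gamma$ with $\Theta(0)=0$.

*Proof.* We have $\sum_jz_j^k=3Z^k+3k(k-1)Z^{k-2}P+O(\rho^{k-3})$. By (18),
$$\frac d{dt}(Z^{k+1}\bar Z)=3iZ^k\Big(kS_1-\frac{2S_2P}{Z^2}+\frac{2(k+1)S_2\bar P}{\bar Z^2}\Big)+O(\rho^{k-3}).$$
Use this to eliminate the term $3Z^k$. Up to $O(1/\rho)$ and the time derivative of a function of weight $k$, $Q$ equals
$$e^{ik\Theta}\big(c_1Pe^{-2i\Theta}-c_2\bar Pe^{2i\Theta}\big),\qquad c_1=3k(k-1)+\frac{5-k}k,\quad c_2=\frac{(k+1)(5-k)}k .$$
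Note that $c_1>c_2>0$. Next use $P=-i\dot P+if+O(\rho^{-2})$, from (19), and $\dot\Theta=O(\rho^{-2})$. We obtain a function $Y_0$ of weight $k$ with
$$Q-\dot Y_0=Q_1+O(1/\rho),\qquad Q_1=ie^{ik\Theta}\big(c_1fe^{-2i\Theta}+c_2\bar fe^{2i\Theta}\big).$$

On $\Gamma$ we have $f=O(\rho^{-2})$. So there $Q-\dot Y_0=e^{ik\Theta}r$, where $r$ is periodic and is $O(1/\rho)$ together with its derivatives. Since $|e^{ik\theta_0}-1|\asymp\rho^{-2}$, the equation
$$\dot\sigma+ik\dot\Theta\,\sigma=r$$
has a periodic solution $\sigma=O(\rho)$ on $\Gamma$. The equation shows that the derivatives of $\sigma$ are $O(1/\rho)$. We can therefore extend $\sigma$ to $\mathcal M$ as a constant of size $O(\rho)$ plus a function of $C^2$ norm $O(1/\rho)$.

Put $Y=Y_0+e^{ik\Theta}\sigma$. Then $\widetilde Q$ vanishes over $\Gamma$, and $\widetilde Q=Q_1+O(1/\rho)$ in $C^1$. Hence $|\widetilde Q|\le C\operatorname{dist}(\cdot,\Gamma)$ uniformly in $\rho$. By (24) and dominated convergence,
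$$\beta\longrightarrow i\Big(c_1e^{i\alpha_0}\hat f+c_2\,\overline{e^{i\alpha_0}\hat f}\Big)\qquad(\rho\to\infty).$$
This limit has modulus at least $(c_1-c_2)|\hat f|>0$. ∎

Fix $\rho$ so large that Lemma 7 holds and $0<k\theta_0<1/10$. From now on constants may depend on $\rho$.

### 4.5. Steering the particle

We use the Smale–Birkhoff theorem in its standard shadowing form, applied to the hyperbolic set $\Gamma\cup\gamma$ (see [GH, §5.3] and [KH, §§6.4, 6.5, 18.1]). Let $\tau$ be the period of $\Gamma$, and let $m$ be a large integer.

Each sequence of integers $p_j\in[m,2m]$, with $p_j=m$ for $j\le0$, determines an orbit in $\mathcal M$. This orbit crosses a fixed section near $\gamma(0)$ at times $t_j$, with $t_0=0$, and has the following properties.

**(a)** We have $t_j-t_{j-1}=p_j\tau+\mathrm{const}+O(e^{-cm})$. On the interval $I_j=[\frac12(t_{j-1}+t_j),\frac12(t_j+t_{j+1})]$, the orbit is within $O(e^{-cm})$ of $\gamma(t-t_j)$.

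**(b)** If two sequences agree up to index $j$, their orbits are within $O(e^{-cm-c(t_j-t)})$ of each other for $0\le t\le t_j+1$.

Lift each orbit to a vortex motion with $\Theta(0)=0$. By (a), as $m\to\infty$, uniformly in the sequence and in $j$,
$$\Theta(t_j)-\Theta(t_{j-1})=p_j\theta_0+\mathrm{const}+o(1),\qquad\int_{I_j}\widetilde Q\,dt=\beta e^{ik\Theta(t_j)}+o(1).\tag{25}$$

A fluid particle $X=|X|e^{i\vartheta}$ obeys
$$\dot{\bar X}=-ik\sum_{j=1}^3\frac{X^{k-1}}{X^k-z_j^k}.$$
Start it at $X(0)=2m$. For the moment, multiply this vector field by a smooth radial cutoff at scale $m$, equal to $0$ for $|X|\le m/2$ and to $1$ for $|X|\ge m$. The modified field is $O(m^{-2})$-Lipschitz in $X$ and in the vortex positions, and $\dot\vartheta=O(m^{-2})$. Define the phases
$$\Phi_j=\arg\beta+k\big(\Theta(t_j)-\vartheta(t_j)\big).$$

Suppose two sequences agree up to index $j$. For large $m$, the Lipschitz constant is smaller than half the rate $c$ in (b). Gronwall's inequality therefore gives, after decreasing $c$,
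$$|\Phi_i-\Phi_i'|\le Ce^{-cm-c(j-i)}\qquad(0\le i\le j).\tag{26}$$
By (25), we also have $\Phi_j-\Phi_{j-1}=kp_j\theta_0+\mathrm{const}+o(1)$.

Begin with all $p_j=m$. For $j=1,2,\dots$ in turn, reset $p_j$ so that $\Phi_j$ is within $1/5$ of $\pi/2$ modulo $2\pi$. This is possible because changing $p_j$ moves $\Phi_{j-1}$ by only $o(1)$, while $kp_j\theta_0$ covers more than a full turn in steps smaller than $1/10$. By (26), all later choices together move $\Phi_j$ by $O(e^{-cm})$. The limiting sequence therefore satisfies
$$\sin\Phi_j\ge\tfrac34\qquad\text{for all }j\ge1.$$

While $|X|\ge m$, expanding the particle equation gives
$$\frac d{dt}|X|^{k+2}=c_3\operatorname{Im}(Qe^{-ik\vartheta})+O(m^{-2}),\qquad c_3=k(k+2)\rho^{k-2}.$$
Hence the quantity $U=|X|^{k+2}/c_3-\operatorname{Im}(Ye^{-ik\vartheta})$ satisfies
$$\dot U=\operatorname{Im}(\widetilde Qe^{-ik\vartheta})+O(m^{-2}).$$
We have $|I_j|=O(m)$ and $\int_{I_j}|\widetilde Q|\,dt=O(1)$. So by (25), the increase of $U$ over each $I_j$ with $j\ge1$ is
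$$|\beta|\sin\Phi_j+o(1)\ge|\beta|/2 .$$

Within any one interval $I_j$, including $I_0$, $U$ varies by $O(1)$, and $Y$ is bounded. For large $m$ it follows that $|X|$ never falls to $m$. The cutoff is thus never active, and $X$ is a true particle trajectory. With $m$ now fixed, $|X(t)|^{k+2}\ge ct$ for all $t\ge0$. This proves the first assertion of Theorem 2.

### 4.6. Smooth vorticity

Fix a finite time $T$. Give the particle and its $k-1$ rotated copies a small positive circulation. By continuous dependence, the resulting $4k$ point vortices do not collide on $[0,T]$, and one of them stays within distance $1$ of $X(t)$.

Replace each vortex by a smooth, nonnegative, radial blob of the same circulation, of radius $\varepsilon$ and height $O(\varepsilon^{-2})$. Marchioro and Pulvirenti [MP] proved that for such data, as $\varepsilon\to0$, the support of each blob converges to the corresponding point vortex uniformly on $[0,T]$.

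We obtain a smooth $k$-fold symmetric solution whose support radius is at least $|X(t)|/2$ on $[0,T]$. Its mass $M$ lies in $[3k,3k+1]$, and its initial support lies in the disc of radius $R_*=3m$. These bounds do not depend on $T$. The rescaled solution
$$R_*^2M^{-1}\,\omega\big(R_*x,\ R_*^2t/M\big)$$
has its initial datum in $\mathcal P_k$. Since $T$ is arbitrary, $\mathcal R_k(t)\ge c't^{1/(k+2)}$ for all $t$. ∎
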